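\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\VV}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Var}{Var}

\numberwithin{equation}{section}

\begin{document}

\title[Essential manifolds and the number of simplices]
{Essential manifolds and the optimal order of the number of simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}


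\begin{abstract}
We prove that the least number of $n$-simplices in a triangulation of
$\R P^n$ is $n^{n/4}e^{O(n)}$.  The lower bound holds for all
essential manifolds, for all closed symplectic manifolds, and for the
Cartesian powers of any closed manifold.  Earlier lower bounds were
exponential in $n$.  We adapt the trace estimate behind the
area-decreasing maps of Burago--Ivanov and Ivanov--Katz, so that it
bounds a Morse index rather than a Jacobian.  The matching upper bound
comes from a random triangulation, whose size is controlled by a
Riemannian volume.
\end{abstract}

\maketitle

\tableofcontents

\section{The B\'ar\'any--Lov\'asz and Avvakumov--Karasev bounds}

Write $f_n(X)$ for the number of $n$-simplices of a complex $X$.  In
1982, I.~B\'ar\'any and L.~Lov\'asz \cite{BL} used the Borsuk--Ulam
theorem to count the facets of centrally symmetric simplicial
polytopes.  Their argument shows that every triangulation $X$ of
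$\R P^n$ satisfies
\begin{equation}
\label{bl}
f_n(X)\geq 2^n .
\end{equation}
S.~Avvakumov and R.~Karasev \cite{AK} extended this inequality to all
spaces with a long cup product.  Their statement allows a wider class
of subdivisions.

\begin{definition}
A \emph{triangulation} of a compact space is a finite simplicial
complex homeomorphic to it.  A \emph{simplicial cell complex} is a CW
complex whose cells are simplices attached by simplicial embeddings.
In the latter, distinct simplices may have the same vertices.
\end{definition}

\begin{theorem}[S.~Avvakumov, R.~Karasev]
\label{ak}
Let $X$ be a simplicial cell complex.  If $k$ cohomology classes of
positive degree have a nonzero product in $H^n(X;\Z_2)$, then
$f_n(X)\geq 2^k$.
\end{theorem}

For simplicial cell complexes homeomorphic to $\R P^n$ this is sharp,
as one sees by dividing the boundary of the cross-polytope by the
antipodal map.  For triangulations, the problem has been to decide
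whether an exponential number of simplices can suffice for spaces such
as $\R P^n$, $\C P^k$ or $(S^2)^k$.  We show that it cannot
(Section~\ref{first}), and we find the order of growth for $\R P^n$
(Section~\ref{second}).

The method comes from systolic geometry.  To prove their Loewner-type
inequalities, S.~Ivanov and M.~Katz \cite{IK}, following \cite{BI},
write a quadratic form as a sum $\sum\lambda_iL_i^2$, where the $L_i$
are functionals of norm one.  They then form a map with coordinates
$\lambda_i^{1/2}f_i$, where the $f_i$ are 1-Lipschitz, and estimate its
Jacobian by a trace.  That trace is at most $\sum\lambda_i$, however
many coordinates there are.  We apply the same device in the space
$\ell_1$ spanned by the vertices of a triangulation, and obtain
estimates which do not depend on the number of vertices.

\section{Essential complexes and the lower bound}
\label{first}

We do not distinguish a simplicial complex from its geometric
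realization.

\begin{definition}
\label{ess}
Let $d\geq1$.  A finite $n$-dimensional simplicial complex~$X$ is
\emph{essential at level $d$} if there are a connected CW complex $Y$
with $\pi_i(Y)=0$ for all $i>d$, and a map $\varphi:X\to Y$, such that
$\varphi$ does not factor up to homotopy through a CW complex of
dimension less than $n$.
\end{definition}

\begin{example}
\label{ex}
A closed manifold which is essential in the sense of M.~Gromov
\cite{Gr} is essential at level $1$.  If classes
$\alpha_i\in H^{d_i}(X;R)$, where $R$ is a commutative ring and
$1\le d_i\leq d$, have a nonzero product in $H^n(X;R)$, then $X$ is
essential at level $d$: take $Y=\prod K(R,d_i)$.
\end{example}

\begin{theorem}
\label{lower}
For every $d\geq1$ there is a constant $c_d>0$ with the following
property.  If $X$ is a pure $n$-dimensional finite simplicial complex
which is essential at level $d$, then
\begin{equation}
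\label{main}
f_n(X)\geq (c_d\,n)^{n/4}.
\end{equation}
\end{theorem}

The theorem is proved in Section~\ref{proofs}.  By Example~\ref{ex},
it has the following consequence.

\begin{corollary}
\label{cor}
Inequality~\eqref{main} holds for every triangulation of a closed
connected $n$-manifold $M$ in each of the following cases:
\begin{enumerate}
\item $M$ is essential, for instance $\R P^n$, a lens space, or an
aspherical manifold, and $d=1$;
\item $M$ is symplectic, for instance $\C P^{n/2}$ or any smooth
complex projective variety, and $d=2$;
\item $M$ is a quaternionic projective space, and $d=4$;
\item $M$ is a product of closed manifolds of dimension at most $d$.
\end{enumerate}
\end{corollary}

Let us compare this with earlier work.  The survey of lower bounds in
\cite[Section~1]{AK} includes those which follow from the $g$-theorem
for manifolds \cite{Ad}.  They are exponential in $n$ for tori and
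projective spaces.  For the torus, Avvakumov and Karasev also obtain the
bound $n^{n-1}/(n-1)!$ from the tensor rank of the determinant.  They
suggest that the true number should be superexponential, at least in
that case.

The number of vertices is better understood.  K.~Adiprasito,
S.~Avvakumov and R.~Karasev \cite{AAK} triangulated $\R P^n$ with
$\exp(O(\sqrt n\log n))$ vertices.  Recently F.~Frick, K.~Hosseini,
E.~Myzelev, A.~Narnapatti and A.~Vasileuski \cite{FHMNV} proved that
$\exp(c\sqrt n)$ vertices are necessary, by means of a topological
version of the Figiel--Lindenstrauss--Milman inequality \cite{FLM}.
Their theorem is the closest relative of Theorem~\ref{lower} known to
us.  Both bounds follow from inequality~\eqref{hilb} below, see
Remark~\ref{vert}.

\section{Optimality: the case of $\R P^n$}
\label{second}

W.~K\"uhnel's triangulation of $\R P^n$ \cite{Ku} is the antipodal
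quotient of the barycentric subdivision of the boundary of an
$(n+1)$-simplex.  It has $(n+2)!/2$ simplices of dimension $n$.  One
can do with roughly the fourth root of this number.

\begin{theorem}
\label{upper}
There are absolute constants $c,C>0$ such that the least number $t_n$
of $n$-simplices in a triangulation of $\R P^n$ satisfies
\begin{equation}
\label{both}
(cn)^{n/4}\leq t_n\leq (Cn)^{n/4}
\end{equation}
for all $n\geq1$.
\end{theorem}

Thus the exponent $\frac14$ in Theorem~\ref{lower} is optimal for
every $d$.  To prove the upper bound we take a polytope modelled on the
construction of \cite{AAK}, and triangulate its facets by the method of
Section~\ref{random}.

\begin{remark}
We do not determine the best constants in~\eqref{both}.  Nor do we
determine the exponent for the other manifolds of Corollary~\ref{cor},
for which it may be larger than $\frac14$.
\end{remark}

\section{Forms of rank one and a trace estimate}

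Let $V$ be a finite set.  We identify $\R^V$ with its dual by the
standard inner product.  The \emph{sign vectors} $L\in\{\pm1\}^V$ are
functionals of norm one on $\ell_1(V)$.  The next lemma takes the place
of the decomposition of the John ellipsoid in \cite{BI,IK}.  It is a
form of the little Grothendieck inequality, see \cite{Pi}, and we
recall the standard proof.

\begin{lemma}
\label{decomp}
Let $Q$ be a positive semidefinite form on $\R^V$ whose diagonal
entries are at most $1$.  Then
\[
Q\leq\sum_i\lambda_iL_i^2,
\]
where the $L_i$ are sign vectors, $\lambda_i\geq0$, and
$\sum\lambda_i=\frac\pi2$.
\end{lemma}

\begin{proof}
After increasing $Q$, we may assume that its diagonal entries equal
$1$.  Let $g$ be a centered Gaussian vector with covariance $Q$, and
let $L$ be the vector of its signs.  Then
$\E\,L_ug_v=\sqrt{2/\pi}\,Q_{uv}$.  Hence for $x\in\R^V$,
\[
\sqrt{2/\pi}\;Q(x)=\E\,\langle L,x\rangle\langle g,x\rangle
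\leq\bigl(\E\,\langle L,x\rangle^2\bigr)^{1/2}Q(x)^{1/2},
\]
that is, $Q\leq\frac\pi2\,\E\,L^2$.
\end{proof}

\begin{lemma}
\label{trace}
Let $H$ be a Euclidean space of dimension at most $n$, and let
$A:H\to\R^V$ be a linear map such that $|A^*L|^2\leq S$ for all sign
vectors~$L$.  If $B$ is a symmetric matrix with entries in $[-1,1]$,
then
\[
|\tr(A^*BA)|\leq 2\sqrt n\,S .
\]
\end{lemma}

\begin{proof}
By convexity, $|A^*L|^2\leq S$ for all $L\in[-1,1]^V$, and in
particular for the columns of $B$.  So the diagonal entries of the
positive semidefinite matrix $Q=BAA^*B$ are at most $S$.
Lemma~\ref{decomp} gives
\[
\tr\bigl((A^*BA)^2\bigr)=\tr(A^*QA)\leq S\sum\lambda_i|A^*L_i|^2
\leq\tfrac\pi2S^2 .
\]
Now apply the Cauchy--Schwarz inequality to the eigenvalues of
$A^*BA$.
\end{proof}

\section{A function of small index}
\label{morse}

Let $X$ be a finite simplicial complex with vertex set $V$.  A simplex
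of $X$ is determined by its vertices, so $X$ is a subcomplex of the
simplex $\Delta\subset\R^V$ of probability vectors on $V$.  This is the
property that simplicial cell complexes lack.

Fix an integer $m\geq2$, and consider the polynomial
\begin{equation}
\label{theta}
\Theta(x)=\sum x_{v_1}\cdots x_{v_m},
\end{equation}
where the sum is over all $(v_1,\dots,v_m)\in V^m$ which do not span a
simplex of~$X$.  For $x\in\Delta$, this is the probability that $m$
independent samples from $x$ fail to span a simplex.  It vanishes on
$X$, so that
\[
U_\eta=\{x\in\Delta:\Theta(x)<\eta\}
\]
is a neighbourhood of $X$ for every $\eta>0$.

For an integer $q\geq1$, let $Z$ be the set of points of $X$ whose
coordinates are multiples of $1/q$, and put $N_q(X)=|Z|$.

\begin{proposition}
\label{compress}
Let $n\geq3$, and suppose that
\begin{equation}
\label{hyp}
\eta>\frac{m^2\sqrt n}{q}\,N_q(X)^{\frac2{n-2}} .
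\end{equation}
Then the inclusion $X\to U_\eta$ factors up to homotopy through a CW
complex of dimension at most $n-1$.
\end{proposition}

As in the argument of Andreotti and Frankel \cite{AF}, the complex will
come from a function all of whose critical points have small index.  We
first construct this function.

Let $\PP$ be the simplex of probability measures on $Z$, and let
\[
b:\PP\to\Delta,\qquad b(\nu)=\sum_{z\in Z}\nu_z\,z,
\]
be the barycenter map.  For $\nu\in\PP$ and a sign vector $L$, put
\[
u_0(\nu)=\frac{\Theta(b(\nu))}{m^2\sqrt n},\qquad
u_L(\nu)=\Var_\nu(L)=\sum_z\nu_z\langle L,z\rangle^2
-\langle L,b(\nu)\rangle^2 .
\]
For $\eps>0$, define a smoothed maximum of these functions and the
constant $1/q$ by
\[
\rho=\eps\log\Bigl(e^{1/(q\eps)}+e^{u_0/\eps}
+\sum_Le^{u_L/\eps}\Bigr).
\]
It satisfies
\begin{equation}
\label{max}
0\leq\rho-\max\bigl\{\tfrac1q,\ u_0,\ \max\nolimits_Lu_L\bigr\}
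\leq\eps\log\bigl(2^{|V|}+2\bigr).
\end{equation}
Finally, let
\begin{equation}
\label{phi}
\Phi(\nu)=\sum_z\nu_z\log\nu_z+\frac{n-2}2\log\bigl(q\rho(\nu)\bigr).
\end{equation}
This function is continuous on $\PP$ and smooth in its interior.
Hessians are taken with respect to the affine structure of $\PP$.

\begin{lemma}
\label{index}
At an interior point of $\PP$, there is no $n$-dimensional tangent
subspace on which $\Hess\Phi$ is negative semidefinite.
\end{lemma}

\begin{proof}
Fix an interior point $\nu$.  Write tangent vectors as
$(h_z\nu_z)_{z\in Z}$, where $\sum h_z\nu_z=0$.  The Hessian of
$\sum\nu_z\log\nu_z$ is then
\[
|h|^2=\sum h_z^2\nu_z,
\]
and we use this Euclidean structure to compute traces.  Every
$n$-dimensional tangent subspace contains an $(n-1)$-dimensional
subspace $H$ on which $d\rho=0$.  It suffices to show that $\Hess\Phi$
has positive trace on $H$.

Let $A:H\to\R^V$ be the restriction of $db$, so that
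$Ah=\sum h_z\nu_z\,z$.  For a sign vector $L$, the vector $A^*L$ is the
orthogonal projection to $H$ of the function
$z\mapsto\langle L,z-b(\nu)\rangle$.  Therefore
\begin{equation}
\label{lip}
|A^*L|^2\leq u_L\leq\rho .
\end{equation}

The smoothed maximum is a convex function of its arguments.  Its
partial derivatives $\lambda_0$, $\lambda_L$ with respect to $u_0$,
$u_L$ are positive, and their sum is at most $1$.  By the chain rule,
\[
\Hess\rho\geq\lambda_0\Hess u_0+\sum_L\lambda_L\Hess u_L .
\]
We estimate the two terms separately.  We have
$\Hess u_L(h,h)=-2\langle L,Ah\rangle^2$.  So the second term equals
$-2|Fh|^2$ on $H$, where $F$ is the linear map with coordinates
$\lambda_L^{1/2}\langle L,Ah\rangle$.  By~\eqref{lip},
\[
\tr(F^*F)=\sum_L\lambda_L|A^*L|^2\leq\rho\sum_L\lambda_L .
\]
Next, the coefficients of $\Theta$ lie between $0$ and the
corresponding coefficients of $(\sum x_v)^m$.  Hence the matrix of second
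derivatives of $\Theta$ at $b(\nu)$ has the form $m^2B$, where $B$ has
entries in $[0,1]$.  By~\eqref{lip} and Lemma~\ref{trace},
\[
\tr(\Hess u_0|_H)=\tfrac1{\sqrt n}\tr(A^*BA)\geq-2\rho .
\]
Together these estimates give $\tr(\Hess\rho|_H)\geq-2\rho$.  Since
$d\rho$ vanishes on~$H$, we have $\Hess\log\rho=\rho^{-1}\Hess\rho$
there.  Thus
\[
\tr(\Hess\Phi|_H)\geq(n-1)-(n-2)>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{compress}]
By~\eqref{hyp}, we can choose $\delta>0$ such that
\[
\eta>\frac{m^2\sqrt n}{q}\bigl(e^\delta|Z|\bigr)^{\frac2{n-2}} .
\]
The first term in~\eqref{phi} is at least $-\log|Z|$.  So if
$\Phi(\nu)\leq\delta$, then $q\rho(\nu)\leq(e^\delta|Z|)^{2/(n-2)}$.
Since $\Theta\circ b\leq m^2\sqrt n\,\rho$, we obtain
\begin{equation}
\label{inside}
b\bigl(\{\Phi\leq\delta\}\bigr)\subset U_\eta .
\end{equation}

For $x\in X$, let $\iota(x)$ be the law of the average of $q$
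independent vertices sampled from $x$.  This average lies in the
smallest simplex of $X$ containing $x$, and hence in $Z$.  We get a
continuous map $\iota:X\to\PP$ with
\[
b(\iota(x))=x,\qquad u_0(\iota(x))=0,\qquad u_L(\iota(x))\leq1/q .
\]
By~\eqref{max}, we can fix $\eps$ so small that $\Phi<\delta/2$ on
$\iota(X)$.  Let $\iota_t=(1-t)\iota+t\bar\nu$, where $\bar\nu$ is the
uniform measure.  Choose $t_0\in(0,1)$ such that $\Phi<\delta/2$ on
$\iota_t(X)$ for all $t\in[0,t_0]$.  Then $\iota_{t_0}(X)$ is a compact
subset of the interior of $\PP$.  By~\eqref{inside}, the map
$b\circ\iota_{t_0}$ is homotopic in $U_\eta$ to the inclusion.

On the interior of $\PP$, consider
\[
\Psi(\nu)=\Phi(\nu)-\eps'\sum_z\log\nu_z+\sum_za_z\nu_z,
\qquad 0<a_z<\eps',
\]
with $\eps'$ so small that $\Psi<\delta/2$ on $\iota_{t_0}(X)$.  The
sublevel sets of $\Psi$ are compact.  By Sard's theorem, the $a_z$ can
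be chosen so that $\Psi$ is a Morse function.  Since
$\Hess\Psi\geq\Hess\Phi$, Lemma~\ref{index} shows that its critical
points have index at most $n-1$.

Take a regular value $\delta'\in(\delta/2,\delta)$.  The set
$W=\{\Psi\leq\delta'\}$ has the homotopy type of a CW complex of
dimension at most $n-1$ \cite[\S3]{Mi}.  It contains $\iota_{t_0}(X)$.
Since $\Psi\geq\Phi$, we have $b(W)\subset U_\eta$ by~\eqref{inside}.
Thus $b\circ\iota_{t_0}:X\to U_\eta$ factors through $W$.
\end{proof}

\section{Extending maps to a neighbourhood}

We now take $m=d+2$ in~\eqref{theta}, and put
\begin{equation}
\label{eta}
K=m^m,\qquad \eta=\eta(d)=\tfrac12(4K)^{-m}.
\end{equation}
Note that $\eta$ depends neither on $X$ nor on its dimension.

\begin{proposition}
\label{extend}
Let $Y$ be a connected CW complex with $\pi_i(Y)=0$ for $i>d$.  Then
every map $\varphi:X\to Y$ is homotopic to the restriction of a map
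$U_\eta\to Y$.
\end{proposition}

The proof is a parametrized version of the familiar observation that a
complex with many cones is highly connected, cf.~\cite{EFM}.

\begin{proof}
For $\mathbf v\in V^j$, where $0\leq j\leq m$, let
$\Theta_{\mathbf v}(x)$ be the probability that $\mathbf v$, together
with $m-j$ independent samples from $x$, fails to span a simplex of
$X$.  Then $\Theta_\emptyset=\Theta$, and
\begin{equation}
\label{avg}
\Theta_{\mathbf v}(x)=\sum_{v\in V}x_v\,\Theta_{(\mathbf v,v)}(x)
\qquad(j<m).
\end{equation}
If $\mathbf v$ is nonempty and $\Theta_{\mathbf v}(x)<1$ for some $x$,
then $\mathbf v$ spans a simplex.

Subdivide $\Delta$ barycentrically until each $\Theta_{\mathbf v}$
varies by less than $\eta$ on each simplex.  Let $\Omega$ be the union
of the closed simplices which meet $U_\eta$.  Then $\Theta<2\eta$ on
$\Omega$, and the subdivided $X$ is a subcomplex of $\Omega$.  Let
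$\Omega'$ be the $(d+1)$-skeleton of $\Omega$, and write $x_\sigma$ for
the barycenter of a simplex $\sigma$.

We claim that one can assign to each simplex $\sigma$ of $\Omega'$ a
vertex $v(\sigma)\in V$ in the support of $x_\sigma$, in such a way that
\begin{equation}
\label{good}
\Theta_{(v(\sigma_1),\dots,v(\sigma_j))}(x_{\sigma_j})\leq(4K)^j\eta
\end{equation}
for every chain $\sigma_1\subsetneq\dots\subsetneq\sigma_j$.  We
proceed by induction on $\dim\sigma$.  The chains of nonempty proper
faces of $\sigma$, including the empty chain, correspond to the ordered
partitions of its vertex set.  So there are at most $K$ of them.
Consider one of length $j$, and let $\mathbf v$ be the corresponding
tuple.  Then $j<m$, and
\[
\Theta_{\mathbf v}(x_\sigma)\leq(4K)^j\eta+\eta\leq2(4K)^j\eta .
\]
Sample a vertex $v$ from $x_\sigma$.  By~\eqref{avg} and Markov's
inequality, the probability that
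$\Theta_{(\mathbf v,v)}(x_\sigma)>(4K)^{j+1}\eta$ is at most $1/(2K)$.
Some $v$ in the support of $x_\sigma$ therefore works for all the
chains at once, which proves the claim.

The right-hand side of~\eqref{good} is less than $1$.  Hence
$x_\sigma\mapsto v(\sigma)$ defines a simplicial map $r$ from the
barycentric subdivision of $\Omega'$ to $X$.  Since $\pi_i(Y)=0$ for
$i\geq d+1$, the map $\varphi\circ r$ extends to a map
$\psi:\Omega\to Y$.

If $\sigma$ lies in a simplex $\tau$ of the original complex $X$, then
$r(\sigma)\subset\tau$, by the condition on supports.  So the
restriction of $r$ to $X\cap\Omega'$ is linearly homotopic in $X$ to
the inclusion.  Thus $\psi|_X$ and $\varphi$ are homotopic on the
$(d+1)$-skeleton of the subdivided $X$.  The obstructions to extending
this homotopy lie in the groups $\pi_i(Y)$ with $i\geq d+2$, which
vanish.
\end{proof}

\section{Random triangulations and volume}
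\label{random}

Let $G\subset\R^k$ be a $k$-dimensional convex polytope.  Each
$\xi\in\R^k$ defines a probability vector $p_\xi$ on the vertices $w$
of $G$, proportional to $e^{\langle\xi,w\rangle}$.  Let $\VV(G)$ be the
volume of this $k$-parameter family in the Fisher metric
$\sum_w dp(w)^2/p(w)$.  In the coordinates $\xi$, the metric is the
covariance matrix $C_\xi$ of $p_\xi$, so that
\[
\VV(G)=\int_{\R^k}\sqrt{\det C_\xi}\;d\xi .
\]
This is an affine invariant of $G$.  For a point, $\VV=1$.

For a set $T$ of $k+1$ vertices, let $D_T$ be the absolute value of the
determinant of the vectors $(1,w)$, $w\in T$, and write
$p_\xi^T=\prod_{w\in T}p_\xi(w)$.  The Cauchy--Binet formula, applied
to $\sum_wp_\xi(w)\,(1,w)\otimes(1,w)$, gives
\begin{equation}
\label{cb}
\det C_\xi=\sum_TD_T^2\,p_\xi^T .
\end{equation}

Recall that generic heights $h_w$ on the vertices define a
\emph{regular triangulation} of $G$, see \cite{DRS}.  An affinely
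independent set $T$ of $k+1$ vertices spans one of its simplices if and
only if the affine function equal to $h$ on $T$ is less than $h$ at all
other vertices.  On each face of $G$, it restricts to the regular
triangulation defined by the same heights.

In \cite{IK}, the coarea formula converts a volume into the existence
of a small fiber.  Here the averaging is over the heights.  The
computation is analogous to the count of real zeros by a volume in
\cite{EK}, and similar random heights occur in the Gaussian--Delaunay
tessellation \cite{GKT}.

\begin{proposition}
\label{gumbel}
Let the heights $h_w$ be independent, with
$\mathbb P(h_w>t)=\exp(-e^t)$ for $t\in\R$.  Then the expected number
of $k$-simplices in the regular triangulation of $G$ is at most
$\sqrt{k!}\;\VV(G)$.
\end{proposition}

\begin{proof}
The heights are almost surely generic.  Fix $T$ with $D_T\neq0$, and
parametrize the heights on $T$ by the affine function
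$\ell(w)=\langle\xi,w\rangle+t$ which interpolates them.  The Jacobian
of this parametrization is $D_T$.  So $T$ occurs with probability
\[
D_T\int_{\R^k}\int_\R\,\prod_{w\in T}e^{\ell(w)}\,
\exp\Bigl(-\sum_we^{\ell(w)}\Bigr)\,dt\,d\xi
=k!\int_{\R^k}D_T\,p_\xi^T\,d\xi .
\]
Here the sum is over all vertices, and we replaced $t$ by the variable
$u=\sum_we^{\ell(w)}$.  We have $\sum_Tp_\xi^T\leq1/(k+1)!$.  By the
Cauchy--Schwarz inequality and~\eqref{cb},
\[
\sum_TD_T\,p_\xi^T\leq\sqrt{\det C_\xi}\big/\sqrt{(k+1)!}\,.
\]
Integration over $\xi$ completes the proof.
\end{proof}

\begin{lemma}
\label{vol}
The invariant $\VV$ has the following properties.
\begin{enumerate}
\item It is multiplicative under Cartesian products.
\item The quantity $\Gamma\bigl(\frac{\dim G+1}2\bigr)\VV(G)$ is
multiplicative under joins.
\item For the $k$-simplex,
$\VV(\Delta^k)=\pi^{(k+1)/2}/\Gamma\bigl(\frac{k+1}2\bigr)$.  For the
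$k$-cube, $\VV=\pi^k$.
\item For the $k$-dimensional cross-polytope,
$\VV\leq4^k\,\VV(\Delta^k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a product, $C_\xi$ is block diagonal, which gives (1).

For the join of polytopes of dimensions $k'$ and $k''$, the family
consists of the vectors $(tp',(1-t)p'')$, where $0<t<1$ and $p'$, $p''$
run over the two given families.  In terms of their metrics $g'$ and
$g''$, the metric is
\[
\frac{dt^2}{t(1-t)}+t\,g'+(1-t)\,g'' .
\]
So the product of the two volumes is multiplied by the beta integral
$B\bigl(\frac{k'+1}2,\frac{k''+1}2\bigr)$, which gives (2).  A simplex
is a join of points and a cube is a product of segments, whence (3).

By~\eqref{cb}, we have
$\sqrt{\det C_\xi}\leq\sum_TD_T(p_\xi^T)^{1/2}$.  If $D_T\neq0$,
conditioning $p_\xi$ on $T$ can only increase the corresponding term,
and turns it into the volume density for the simplex spanned by $T$.
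So each term has integral at most $\VV(\Delta^k)$.  A cross-polytope
has $2k$ vertices, so there are at most $4^k$ terms.
\end{proof}

\section{Proofs of the two theorems}
\label{proofs}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $m=d+2$, take $\eta$ from~\eqref{eta}, and put
$\kappa=\eta/m^2<1$.  We prove~\eqref{main} with
$c_d=\kappa^2/1024$.  For $n\leq2$ there is nothing to prove, so let
$n\geq3$.

Let $\varphi:X\to Y$ be as in Definition~\ref{ess}.  By
Proposition~\ref{extend}, it factors up to homotopy through the
inclusion $X\to U_\eta$.  Hence that inclusion does not factor up to
homotopy through a complex of dimension less than $n$.  By
Proposition~\ref{compress}, inequality~\eqref{hyp} fails for every
$q\geq1$.  In other words,
\begin{equation}
\label{hilb}
N_q(X)\geq\Bigl(\frac{\kappa\,q}{\sqrt n}\Bigr)^{\frac{n-2}2}.
\end{equation}
Now take $q=n$.  An $n$-simplex contains $\binom{2n}n\leq4^n$ points
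whose coordinates are multiples of $1/n$.  Since $X$ is pure,
\[
f_n(X)\geq4^{-n}\bigl(\kappa\sqrt n\bigr)^{\frac{n-2}2}
\geq4^{-n}n^{-1/2}(\kappa^2n)^{n/4}\geq(c_dn)^{n/4},
\]
where the last step uses $n\leq2^n$.
\end{proof}

\begin{remark}
\label{vert}
We also have $N_q(X)\leq f_0(X)^q$.  Taking
$q=\lceil e\sqrt n/\kappa\rceil$ in~\eqref{hilb} gives
$f_0(X)\geq\exp(c_d'\sqrt n)$ with $c_d'>0$.  For $\R P^n$ this
recovers the bound of \cite{FHMNV}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{upper}]
The lower bound is a case of Corollary~\ref{cor}.  For the upper bound,
let $s=\lceil\sqrt{n+1}\,\rceil$.  Partition the coordinates of
$\R^{n+1}$ into $a\leq s$ nonempty blocks, of sizes
$n_1,\dots,n_a\leq s$.  Let $P_1$ be the convex hull of the vectors
which have entries $\pm1$ throughout one block and vanish on the
others.  Let $P_2$ be the product of the cross-polytopes of the blocks.
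The Minkowski sum
\[
P=P_1+P_2
\]
is a centrally symmetric polytope of dimension $n+1$.

\emph{The faces of $P$.}  For $y\neq0$, denote by a superscript $y$ the
face on which $\langle y,\cdot\rangle$ is maximal.  Then
$P^y=P_1^y+P_2^y$.  Let $I$ be the set of blocks on which $y$ has the
largest $\ell_1$-norm, and let $z_i$ be the number of zero entries of
$y$ in block~$i$.

The face $P_1^y$ is the convex hull of cubes indexed by $i\in I$.  The
$i$th cube has dimension $z_i$, and is obtained by prescribing the
value $\operatorname{sign}y_j$ to each coordinate $j$ of block $i$ with
$y_j\neq0$.  The affine hulls of these cubes miss the origin and lie
in independent subspaces, so $P_1^y$ is their join.

The face $P_2^y$ is a product with one factor for each block.  If $y$
vanishes on the block, the factor is the whole cross-polytope.
Otherwise it is the simplex with vertices $(\operatorname{sign}y_j)e_j$,
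where $j$ runs over the coordinates of the block at which $|y_j|$ is
largest.

Let $k_i$ be the dimension of the $i$th factor of $P_2^y$, and let
$k_0=\dim P_1^y$.  Then
\[
\dim P^y\leq\sum_{i=0}^ak_i
=-1+\sum_{i\in I}(z_i+k_i+1)+\sum_{1\le i\le a,\ i\notin I}k_i
\leq-1+\sum_{i=1}^an_i=n .
\]
For a facet, both inequalities are equalities.  The first equality
shows that $P^y$ is affinely isomorphic to $P_1^y\times P_2^y$.  The
second shows that $y$ vanishes on the blocks outside $I$, and that its
nonzero entries within any block have the same absolute value.  Hence
the signs of the entries determine $y$ up to a positive factor.  In
particular, $P$ has at most $3^{n+1}$ facets.

\emph{The volume of a facet.}  Write $\lesssim$ for an inequality which
holds up to a factor $C_0^n$, where $C_0$ is an absolute constant, and
put $0^0=1$.  For a facet $P^y$, Lemma~\ref{vol} and Stirling's formula
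give
\[
\VV(P_2^y)\lesssim\prod_{i=1}^ak_i^{-k_i/2},\qquad
\VV(P_1^y)\lesssim k_0^{-k_0/2}\prod_{i\in I}z_i^{z_i/2}
\leq(s/k_0)^{k_0/2}.
\]
In the last step we used $z_i\leq s$ and $\sum_{i\in I}z_i\leq k_0$.
The inequality $(u/k)^k\leq e^u$, applied with $u=s$ and with $u=s^2$,
yields
\[
k_i^{-k_i}\leq e^s\,s^{-k_i},\qquad
(s/k_0)^{k_0}\leq e^{s^2}s^{-k_0}.
\]
Since $\sum_{i=0}^ak_i=n$, $a\leq s$ and $n\leq s^2\leq8n$, we conclude
that
\begin{equation}
\label{facet}
\VV(P^y)=\VV(P_1^y)\,\VV(P_2^y)\lesssim e^{s^2}s^{-n/2}
\lesssim n^{-n/4}.
\end{equation}

\emph{The triangulation.}  Give each pair of opposite vertices of $P$ a
common random height, independently for different pairs, with the law
of Proposition~\ref{gumbel}.  No facet contains opposite vertices, so
the heights on any one facet are independent.  The regular
triangulations of the facets agree on common faces.  They form a
centrally symmetric triangulation $\Sigma$ of $\partial P$ with no new
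vertices.  By Proposition~\ref{gumbel} and~\eqref{facet},
\[
\E\,f_n(\Sigma)\lesssim3^{n+1}\sqrt{n!}\;n^{-n/4}\lesssim n^{n/4}.
\]
Fix generic heights for which $f_n(\Sigma)$ does not exceed its
expectation.

\emph{The quotient.}  It remains to check that $\Sigma/\{\pm1\}$, which
is homeomorphic to $\R P^n$, is a simplicial complex.  Each vertex $w$
of $P$ is uniquely a sum $w_1+w_2$ of vertices of $P_1$ and $P_2$, and
$w\in P^y$ implies $w_i\in P_i^y$.  If $w$ and $w'$ are vertices of the
same face $P^y$, then
\begin{equation}
\label{one}
\langle w_1,w_2'\rangle=1 .
\end{equation}
Indeed, $w_1$ is supported on a block on which $y$ is nonzero.  On that
block $w_2'$ equals $(\operatorname{sign}y_j)e_j$ for some $j$ with
$y_j\neq0$, and the $j$th entry of $w_1$ is also
$\operatorname{sign}y_j$.

By~\eqref{one}, no vertex of $\Sigma$ is adjacent to both $w'$ and
$-w'$.  Suppose that simplices $\sigma$ and $\sigma'$ of $\Sigma$ have
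the same vertices up to sign.  Replacing $\sigma'$ by $-\sigma'$ if
necessary, we may assume that they share a vertex, and then they must
share all their vertices.  Moreover, no simplex contains opposite
vertices.  So the simplices of the quotient are embedded and are
determined by their vertices, as required.
\end{proof}

\end{document}
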